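\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}{Conjecture}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ov}{\overline}
\newcommand{\chivec}{\chi_{\mathrm{vec}}}

\title{The entanglement-assisted Shannon capacity\\ of a graph is not its Lov\'asz number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove the conjecture, dating from 2010, that the entanglement-assisted Shannon capacity of every graph equals its Lov\'asz number. We bound this capacity in terms of the square roots of the absolute eigenvalues of a weighted adjacency matrix with unit diagonal. The bound holds for all shared states and all measurements. It rests on a trace inequality for the positive part of a Schur product.

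For the McLaughlin graph the capacity is below $31.2$, while the Lov\'asz number is $55$. On $n$ vertices, the capacity can be logarithmic while the Lov\'asz number is polynomial, and it can be polylogarithmic while the Lov\'asz number is $n^{1/2-\varepsilon}$. Consequently, the entanglement-assisted zero-error capacity of classical channels is not additive.

We also show that the doubly nonnegative relaxation cannot detect any of these gaps: over strong powers, Schrijver's number regularizes to the Lov\'asz number for every graph.
\end{abstract}

\section{Introduction}

Let $G$ be a graph on a set $V$ of $n$ vertices, and write $x\simeq y$ when $x$ and $y$ are equal or adjacent. We regard $V$ as the input alphabet of a noisy channel in which adjacent inputs can be confused. One use of the channel carries $\alpha(G)$ messages without error. The Shannon capacity is $\Theta(G)=\lim_t\alpha(G^{\boxtimes t})^{1/t}$, where $\boxtimes$ is the strong product.

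Cubitt, Leung, Matthews and Winter \cite{CLMW} discovered that more messages can be sent when the two parties share an entangled state. The number of messages is then $\alpha^*(G)$, the largest $m$ for which there are positive semidefinite (PSD) matrices $\rho$ and $\rho^i_x$, for $1\le i\le m$ and $x\in V$, of any common order, such that
\begin{align}
&\tr\rho=1,\qquad \sum_{x\in V}\rho^i_x=\rho\quad\text{for every } i,\label{eq:code1}\\
&\rho^i_x\rho^j_y=0\quad\text{whenever } i\ne j \text{ and } x\simeq y.\label{eq:code2}
\end{align}
Here $\rho^i_x$ is the unnormalized state of the receiver when the sender measures according to the message $i$ and obtains the channel input $x$. The \emph{entanglement-assisted Shannon capacity} is
\[
\Theta^*(G)=\lim_{t\to\infty}\alpha^*(G^{\boxtimes t})^{1/t}.
\]
Beigi \cite{Beigi} and Duan, Severini and Winter \cite{DSW} proved that
\begin{equation}\label{eq:sandwich}
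\Theta(G)\le\Theta^*(G)\le\vartheta(G),
\end{equation}
where the Lov\'asz number \cite{Lovasz} is the following maximum over real symmetric matrices:
\begin{align}
\vartheta(G)=\qquad\max\quad&\lambda_{\max}(Y)\label{eq:theta}\\
\text{subject to}\quad&Y_{xx}=1\ \text{ for } x\in V,\nonumber\\
&Y_{xy}=0\ \text{ for } xy\in E(G),\nonumber\\
&Y\succeq0.\nonumber
\end{align}

Say that a matrix $B$ indexed by $V$ \emph{fits} $G$ if $B_{xx}=1$ for all $x$ and $B_{xy}=0$ whenever $x\not\simeq y$. Haemers \cite{Haemers} separated $\Theta$ from $\vartheta$ by showing that $\Theta(G)\le\rank B$ for such a matrix over any field. His bound can fail in the presence of entanglement. Leung, Man\v{c}inska, Matthews, Ozols and Roy \cite{LMMOR} found graphs for which $\Theta^*(G)=\vartheta(G)$ exceeds the rank bound over $\mathbb F_2$. These examples support the following conjecture, which grew out of \cite{Beigi,DSW} and is discussed in \cite{CMRSSW,WD,LZ}.

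\begin{conjecture}\label{conj}
Every graph $G$ satisfies $\Theta^*(G)=\vartheta(G)$.
\end{conjecture}

Three neighboring statements are known to be false. Cubitt, Man\v{c}inska, Roberson, Severini, Stahlke and Winter \cite{CMRSSW} showed that $\alpha^*(G)$ can be smaller than $\lfloor\vartheta(G)\rfloor$, which concerns a single use of the channel. Wang and Duan \cite{WD} refuted the analogue for quantum channels, using a channel that does not come from a graph. Closest to our work, Li and Zuiddam \cite{LZ} proved that the real and complex rank bounds remain valid if the state is maximally entangled and the measurements are projective; see \cite{GGL} for a tracial extension. They deduced that either these restrictions lower the capacity of some graph or Conjecture~\ref{conj} fails. To our knowledge, no upper bound on $\Theta^*(G)$ itself was known to be smaller than $\vartheta(G)$ for any graph.

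Our main result provides such a bound. For a Hermitian matrix $B$, let $|B|=(B^2)^{1/2}$.

\begin{theorem}\label{thm:main}
Let $B$ be a Hermitian matrix that fits $G$, and let $R=|B|^{1/2}$. Then
\[
\Theta^*(G)\le \tr R\cdot\max_{x\in V}R_{xx}.
\]
In particular, if $R$ has constant diagonal and $\mu_1,\dots,\mu_n$ are the eigenvalues of $B$, then
\[
\Theta^*(G)\le\frac1n\Big(\sum_{j=1}^n\sqrt{|\mu_j|}\Big)^2.
\]
\end{theorem}

\begin{corollary}\label{cor:mcl}
Conjecture~\ref{conj} is false. The McLaughlin graph has $\vartheta(G)=55$ and
\[
\Theta^*(G)\le\frac{133+4\sqrt{33}}5<31.2.
\]
\end{corollary}

Behind Theorem~\ref{thm:main} is a matrix inequality that makes no reference to graphs. Its useful feature is that $M$ need not be PSD. We write $M=M^+-M^-$ for the Jordan decomposition.

\begin{lemma}\label{lem:key}
Let $W=(W_1\mid\cdots\mid W_m)$ be a complex matrix whose columns are divided into $m$ blocks, and suppose that $W_iW_i^*\succeq0$ satisfies $W_iW_i^*\preceq S$ for every $i$. If $M$ is Hermitian, block diagonal with respect to this division, and $M\preceq W^*W$, then
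\[
\tr M^+\le\tr S.
\]
\end{lemma}

The same lemma shows that the complex rank bound survives arbitrary entanglement, provided we pay for the lengths of the vectors in a factorization.

\begin{theorem}\label{thm:rank}
Let $a_x,b_x\in\mathbb C^r$, for $x\in V$, be vectors of squared length at most $\gamma$. If the matrix $B_{xy}=a_x^*b_y$ fits $G$, then $\Theta^*(G)\le\gamma r$.
\end{theorem}

We use this to show that $\vartheta$ can be exponentially larger than $\Theta^*$.

\begin{theorem}\label{thm:gap}
\begin{enumerate}
\item[(a)] There are vertex-transitive graphs of arbitrarily large order $n$ with
\[
\Theta^*(G)\le10\log_2n\qquad\text{and}\qquad\vartheta(G)\ge n^{0.09}.
\]
\item[(b)] For every $\varepsilon>0$ there are a constant $C$ and vertex-transitive graphs of arbitrarily large order $n$ with
\[
\Theta^*(G)\le(\log_2n)^C\qquad\text{and}\qquad\vartheta(G)\ge n^{1/2-\varepsilon}.
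\]
\end{enumerate}
\end{theorem}

Conjecture~\ref{conj} would have implied that $\Theta^*$ is multiplicative under strong products and additive under disjoint unions. For $\Theta$, these properties were disproved by Haemers \cite{Haemers} and Alon \cite{Alon}, respectively. They fail with entanglement too.

\begin{corollary}\label{cor:add}
For every $\varepsilon>0$ there are graphs of arbitrarily large order $n$ such that
\[
\Theta^*(G)\,\Theta^*(\ov G)\le n^{1/2+\varepsilon}\qquad\text{and}\qquad\Theta^*(G\boxtimes\ov G)=n.
\]
There are also graphs $G$ and $H$ with $\Theta^*(G\sqcup H)>\Theta^*(G)+\Theta^*(H)$.
\end{corollary}

Our last result concerns a more obvious line of attack on the conjecture. Schrijver's number $\vartheta'(G)$ \cite{Schrijver}, which is the vector chromatic number $\chivec(\ov G)$, is defined by
\begin{align}
\vartheta'(G)=\qquad\max\quad&\langle J,Z\rangle\label{eq:schrijver}\\
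\text{subject to}\quad&\tr Z=1,\quad Z\circ A=0,\nonumber\\
&Z\ge0,\quad Z\succeq0,\nonumber
\end{align}
where $A$ is the adjacency matrix of $G$. The one-shot separation in \cite{CMRSSW} comes from the inequalities $\alpha^*(G)\le\vartheta'(G)\le\vartheta(G)$. Since $\vartheta'$ is not multiplicative \cite{CMRSSW} (see also \cite{ADRSW}), this leaves the question of whether any of the gap between $\vartheta'$ and $\vartheta$ persists in high powers. We show that none does, at the exponential scale.

\begin{theorem}\label{thm:schrijver}
For every graph $G$,
\[
\lim_{t\to\infty}\vartheta'(G^{\boxtimes t})^{1/t}=\vartheta(G).
\]
\end{theorem}

\subsection{Proof strategy}

Our argument shares ingredients with the method that Coutinho, Spier and Zhang \cite{CSZ} developed for sums of squares of adjacency eigenvalues. They restrict a PSD matrix to a graph by a Schur product and control the result with Schur's product theorem and Cauchy--Schwarz. Following Ando and Lin \cite{AL}, they reach an indefinite matrix through its positive part. To get below the value of the semidefinite program, they then impose a bound on the rank.

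In our setting the PSD matrix is the Gram matrix $X$ of an entanglement-assisted code, and we take its Schur product with a matrix $B$ that fits $G$. The product is block diagonal, with one block of trace $1$ for each message. For maximally entangled states, an estimate of the Schur square of $X$ as in \cite{CSZ}, together with a rank count, already bounds the number of blocks. For general states we do not count dimensions. We dominate $X\circ B$ by $X\circ|B|$ and apply Lemma~\ref{lem:key} to its positive part. The sum $\sum_j\sqrt{|\mu_j|}$ then takes over the role of the rank. We do not use the inequality for $\chivec$ from \cite{CSZ}, and Theorem~\ref{thm:schrijver} shows that the program for $\chivec$ alone could not give a separation.

The graphs of Theorem~\ref{thm:gap} live on the Hamming cube, and only a few distances are allowed between non-adjacent vertices. A polynomial of low degree supplies the fitting matrix, and estimates for Krawtchouk polynomials supply a solution of \eqref{eq:theta}. For Theorem~\ref{thm:schrijver} we build a doubly nonnegative matrix from a telescoping sum of rescaled Schur squares.

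\subsection{Organization}

Section~\ref{sec:conj} contains the proofs of Lemma~\ref{lem:key}, Theorems~\ref{thm:main} and~\ref{thm:rank}, and Corollary~\ref{cor:mcl}. Theorem~\ref{thm:gap} and Corollary~\ref{cor:add} are proved in Section~\ref{sec:gap}, and Theorem~\ref{thm:schrijver} in Section~\ref{sec:schrijver}. Section~\ref{sec:final} lists open problems.

\subsection{Quick reference for notation}

\begin{enumerate}
\item $A$ and $\ov A$ are the adjacency matrices of $G$ and of its complement $\ov G$. The identity and all-ones matrices are $I$ and $J$.
\item $X^*$ is the conjugate transpose, $\langle X,Y\rangle=\tr(X^*Y)$, and $\|X\|$ is the Frobenius norm.
\item $X\circ Y$ is the Schur (entrywise) product and $X\otimes Y$ is the Kronecker product.
\item $X\ge0$ means that $X$ is entrywise nonnegative, and $X\preceq Y$ means that $Y-X$ is PSD.
\item $h$ is the binary entropy function, so that $2^{h(j/d)d}/(d+1)\le\binom dj\le2^{h(j/d)d}$.
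\end{enumerate}
We use three facts from \cite{Lovasz}. First, $\vartheta(G\boxtimes H)=\vartheta(G)\vartheta(H)$. Second, $\vartheta(G)\vartheta(\ov G)=n$ if $G$ is vertex-transitive. Third, a $k$-regular graph with least eigenvalue $\tau<0$ has $\vartheta(G)\le-n\tau/(k-\tau)$.

\section{The capacity conjecture}\label{sec:conj}

We begin by encoding a solution of \eqref{eq:code1} and \eqref{eq:code2} in a single matrix. Take spectral decompositions
\[
\rho^i_x=\sum_k v_{ixk}v_{ixk}^*,
\]
and let $X$ be the Gram matrix of all the vectors $v_{ixk}$. For a matrix $B$ indexed by $V$, let $\widehat B$ be the matrix of the same order as $X$ whose entry in position $(ixk,jyl)$ is $B_{xy}$. It is obtained from $B$ by repeating rows and columns. Hence $\rank\widehat B\le\rank B$, and $\widehat B$ is PSD whenever $B$ is. We divide the indices into $m$ blocks according to the message $i$.

\begin{lemma}\label{lem:block}
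If $B$ fits $G$, then $X\circ\widehat B$ is block diagonal and has trace $m$.
\end{lemma}

\begin{proof}
Consider the position $(ixk,jyl)$ with $i\ne j$. If $x\not\simeq y$, then $B_{xy}=0$. If $x\simeq y$, then \eqref{eq:code2} says that $\rho^i_x$ and $\rho^j_y$ have orthogonal ranges, so $v_{ixk}^*v_{jyl}=0$. Since $B$ has unit diagonal, the trace is $\sum_{i,x}\tr\rho^i_x=m$ by \eqref{eq:code1}.
\end{proof}

Observe also that if $B$ fits $G$, then $B^{\otimes t}$ fits $G^{\boxtimes t}$.

\subsection{A quick bound for maximally entangled states}

The following special case is not needed later, but it shows the Schur product at work. The shared state is maximally entangled when $\rho$ is a multiple of the identity. Unlike \cite{LZ}, we allow arbitrary measurements, at the price of a condition on the entries of $B$.

\begin{proposition}\label{prop:flat}
Suppose that $B$ fits $G$ and that $|B_{xy}|\le1$ for all $x,y$. Every solution of \eqref{eq:code1} and \eqref{eq:code2} in which $\rho$ is a multiple of the identity has $m\le\rank B$.
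\end{proposition}

\begin{proof}
Let $\rho=I/D$ and $M=X\circ\widehat B$. The $i$th diagonal block $X_i$ of $X$ has the same nonzero eigenvalues as $\sum_{x,k}v_{ixk}v_{ixk}^*=\rho$. By Lemma~\ref{lem:block} and the bound on the entries of $B$,
\[
\|M\|^2\le\sum_i\|X_i\|^2=m/D.
\]
Moreover, $\rank M\le\rank X\cdot\rank B\le D\rank B$. Cauchy--Schwarz for the singular values of $M$ gives
\[
m^2=(\tr M)^2\le\rank M\cdot\|M\|^2\le m\rank B.\qedhere
\]
\end{proof}

For instance, the complement of the Schl\"afli graph has $\vartheta(G)=9$ and $\rank(I-A)=7$ \cite{Haemers}. So $t$ uses of this channel carry at most $7^t$ messages when the state is maximally entangled. For a general state of order $D$, the argument loses the factor $D\tr\rho^2$, over which we have no control.

\subsection{Arbitrary states}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $\Pi$ be the orthogonal projection onto the sum of the eigenspaces of $M$ with positive eigenvalue. Both $\Pi$ and $M^+$ are block diagonal, because $M$ is. Denote their blocks by $\Pi_i$ and $M_i^+$. We have
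\[
M^+=\Pi M\Pi\preceq(W\Pi)^*(W\Pi),
\]
that is, $\|(M^+)^{1/2}z\|\le\|W\Pi z\|$ for every vector $z$. The rule $W\Pi z\mapsto(M^+)^{1/2}z$ therefore defines a linear contraction on the range of $W\Pi$. Extending it by zero on the orthogonal complement, we obtain a matrix $T$ with
\[
T^*T\preceq I\qquad\text{and}\qquad TW\Pi=(M^+)^{1/2}.
\]
Let $T_i$ be the $i$th block of rows of $T$. Comparing diagonal blocks gives $T_iW_i\Pi_i=(M_i^+)^{1/2}$, and so
\[
\tr M_i^+=\|T_iW_i\Pi_i\|^2\le\|T_iW_i\|^2=\langle T_i^*T_i,W_iW_i^*\rangle\le\langle T_i^*T_i,S\rangle.
\]
Since $\sum_iT_i^*T_i=T^*T\preceq I$ and $S\succeq0$, summing over $i$ yields $\tr M^+\le\tr S$.
\end{proof}

The matrices $T_i^*T_i$ can be read as a measurement, and the last step is then the standard bound on the success probability in state discrimination \cite{YKL}. We next combine the lemma with Schur's product theorem.

\begin{lemma}\label{lem:oneshot}
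Let $B$ be a Hermitian matrix that fits $G$. Let $P$ be the Gram matrix of vectors $p_x$, $x\in V$, and suppose that
\[
B\preceq P\qquad\text{and}\qquad p_xp_x^*\preceq\Omega\ \text{ for every }x\in V.
\]
Then $\alpha^*(G)\le\tr\Omega$.
\end{lemma}

\begin{proof}
Take a solution of \eqref{eq:code1} and \eqref{eq:code2} with $m$ messages, and put $M=X\circ\widehat B$. Let $W$ be the matrix with columns $v_{ixk}\otimes p_x$, so that $W^*W=X\circ\widehat P$. By Schur's product theorem,
\[
W^*W-M=X\circ(\widehat P-\widehat B)\succeq0.
\]
For each message $i$, equation \eqref{eq:code1} gives
\[
W_iW_i^*=\sum_x\rho^i_x\otimes p_xp_x^*\preceq\sum_x\rho^i_x\otimes\Omega=\rho\otimes\Omega.
\]
Lemma~\ref{lem:block} now allows us to apply Lemma~\ref{lem:key} with $S=\rho\otimes\Omega$. We get
\[
m=\tr M\le\tr M^+\le\tr(\rho\otimes\Omega)=\tr\Omega.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
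Let $c=\max_xR_{xx}$, and let $p_x=Re_x$ be the columns of $R$. Their Gram matrix is $R^2=|B|\succeq B$. Cauchy--Schwarz for the PSD form $R$ gives
\[
|z^*Re_x|^2\le R_{xx}\cdot z^*Rz
\]
for every $z$. Thus $p_xp_x^*\preceq cR$, and Lemma~\ref{lem:oneshot} shows that $\alpha^*(G)\le c\tr R$.

Now apply this inequality to $G^{\boxtimes t}$ and $B^{\otimes t}$. Since $|B^{\otimes t}|^{1/2}=R^{\otimes t}$, we obtain $\alpha^*(G^{\boxtimes t})\le(c\tr R)^t$ for every $t$, which proves the first assertion. If $R$ has constant diagonal, then $c=\tr R/n$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The Hermitian matrix $(B+B^*)/2$ fits $G$. It equals $P-Q$, where $P$ and $Q$ are the Gram matrices of the vectors $p_x=(a_x+b_x)/2$ and $q_x=(a_x-b_x)/2$. As $\|p_x\|^2\le\gamma$, Lemma~\ref{lem:oneshot} applies with $\Omega=\gamma I_r$ and gives $\alpha^*(G)\le\gamma r$. Tensor products of the vectors $a_x$, and of the vectors $b_x$, satisfy the hypothesis for $G^{\boxtimes t}$ with parameters $r^t$ and $\gamma^t$. Hence $\alpha^*(G^{\boxtimes t})\le(\gamma r)^t$.
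\end{proof}

\subsection{Two strongly regular counterexamples}

In a strongly regular graph, every polynomial in $A$ is a linear combination of $I$, $A$ and $J$, and so has constant diagonal. If $B$ is a polynomial in $A$, then so is $|B|^{1/2}$, and the second bound of Theorem~\ref{thm:main} applies. For the two graphs below, see \cite{BvM}.

\begin{proof}[Proof of Corollary~\ref{cor:mcl}]
The McLaughlin graph is vertex-transitive and strongly regular, with parameters $(275,112,30,56)$. Its eigenvalues are $112$, $2$ and $-28$, with multiplicities $1$, $252$ and $22$. The corresponding eigenvalues of $\ov A$ are $162$, $-3$ and $27$. Therefore $I+\ov A/3$ is feasible for \eqref{eq:theta} and has value $55$. The bound for regular graphs gives $\vartheta(G)\le275\cdot28/140=55$, so $\vartheta(G)=55$.

The matrix $B=I-A/2$ fits $G$. Its nonzero eigenvalues are $-55$, once, and $15$, with multiplicity $22$. By Theorem~\ref{thm:main},
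\[
\Theta^*(G)\le\frac{(\sqrt{55}+22\sqrt{15})^2}{275}=\frac{133+4\sqrt{33}}5.\qedhere
\]
\end{proof}

A smaller example is the collinearity graph of the generalized quadrangle of order $(3,9)$. It has $112$ vertices and eigenvalues $30$, $2$ and $-10$, with multiplicities $1$, $90$ and $21$. The same two matrices give $\vartheta(G)=28$ and
\[
\Theta^*(G)\le\frac{(\sqrt{14}+21\sqrt6)^2}{112}<27.2.
\]

\section{Large gaps}\label{sec:gap}

\subsection{Graphs with few non-adjacent distances}

Let $L$ be a set of integers in $[1,d/2]$. Define $H(d,L)$ to be the graph on $\{-1,1\}^d$ in which two distinct vertices are adjacent unless their Hamming distance belongs to $L$. It is vertex-transitive and has $n=2^d$ vertices.

\begin{lemma}\label{lem:upper}
We have
\[
\Theta^*(H(d,L))\le\prod_{w\in L}(d+1)\Big(\frac dw-1\Big).
\]
\end{lemma}

\begin{proof}
For $w\in L$, consider the following vectors in $\mathbb R^{d+1}$:
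\[
a^w_x=\Big(\frac x{\sqrt{2w}},\ \sqrt{\frac d{2w}-1}\Big),\qquad
b^w_x=\Big(\frac x{\sqrt{2w}},\ -\sqrt{\frac d{2w}-1}\Big).
\]
They have squared length $d/w-1$. Since $x^{\mathsf T}y=d-2\dist(x,y)$, the inner product of $a^w_x$ and $b^w_y$ is $1-\dist(x,y)/w$. Now apply Theorem~\ref{thm:rank} to $a_x=\bigotimes_{w\in L}a^w_x$ and $b_x=\bigotimes_{w\in L}b^w_x$.
\end{proof}

Two lower bounds on $\vartheta$ are proved in the next subsections. The exponential growth in the first is known: Bri\"et, Buhrman, Leung, Piovesan and Speelman \cite{BBLPS} established it for single-distance graphs in their work on one-round communication complexity. We include the argument to obtain an explicit exponent.

\begin{lemma}\label{lem:one}
If $d$ is a sufficiently large multiple of $20$, then $\vartheta(H(d,\{d/10\}))\ge2^{0.09d}$.
\end{lemma}

\begin{lemma}\label{lem:many}
For every $\eta>0$ there are integers $1\le l_0<s$ with the following property. If $\Delta$ is a sufficiently large even integer, $d=2s\Delta$ and $L=\{l\Delta:l_0\le l\le s\}$, then $\vartheta(H(d,L))\ge2^{(1/2-2\eta)d}$.
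\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For the graphs of Lemma~\ref{lem:one}, Lemma~\ref{lem:upper} gives $\Theta^*\le9(d+1)\le10d$. This proves (a). For the graphs of Lemma~\ref{lem:many} with $\eta=\varepsilon/2$, it gives $\Theta^*\le(2s(d+1))^s$, which is at most $d^{s+1}$ for large $d$. This proves (b).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:one}}

We first recall some standard facts about the Hamming scheme. Let $A_j$ be the distance-$j$ matrix of the cube, and put
\[
U_j=\binom dj^{-1/2}A_j,\qquad\beta_j=\sqrt{j(d-j+1)}.
\]
The eigenvalues of $A_1$ are $d-2k$, with multiplicity $\binom dk$, for $0\le k\le d$. From the identity $A_1A_j=(j+1)A_{j+1}+(d-j+1)A_{j-1}$ we get $U_j=u_j(A_1)$, where the normalized Krawtchouk polynomials $u_j$ are defined by $u_{-1}=0$, $u_0=1$ and
\begin{equation}\label{eq:rec}
\beta_{j+1}u_{j+1}(\lambda)=\lambda u_j(\lambda)-\beta_ju_{j-1}(\lambda).
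\end{equation}
The polynomial $u_j$ is even when $j$ is even. Since $A_j$ is nonnegative with row sums $\binom dj$, and since $\|U_j\|^2=2^d$, we have
\begin{equation}\label{eq:size}
|u_j(d-2k)|\le u_j(d)=\binom dj^{1/2}\qquad\text{and}\qquad\binom dk\,u_j(d-2k)^2\le2^d.
\end{equation}
Finally, $\beta_j$ increases with $j$ for $j\le d/2$, and in this range
\begin{equation}\label{eq:mono}
\lambda\ge2\beta_j\quad\Longrightarrow\quad1=u_0(\lambda)\le u_1(\lambda)\le\dots\le u_j(\lambda).
\end{equation}
Indeed, if $i<j$ and $0\le u_{i-1}(\lambda)\le u_i(\lambda)$, then \eqref{eq:rec} gives
\[
\beta_{i+1}u_{i+1}(\lambda)\ge(2\beta_{i+1}-\beta_i)u_i(\lambda)\ge\beta_{i+1}u_i(\lambda).
\]

Now let $w=d/10$, which is even. We have $2\beta_w=2\sqrt{w(9w+1)}<6w+2$. If $k<d/5$ or $k>4d/5$, then $|d-2k|\ge6w+2$, so $u_w(d-2k)>0$ by \eqref{eq:mono}. For the remaining values of $k$, \eqref{eq:size} gives
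\[
|u_w(d-2k)|\le c:=\Big(2^d\Big/\binom d{d/5}\Big)^{1/2}.
\]
Hence $I+U_w/c$ is feasible for \eqref{eq:theta}, and
\[
\vartheta(H(d,\{w\}))\ge\frac{u_w(d)}c\ge\frac{2^{(h(1/10)+h(1/5)-1)d/2}}{d+1}.
\]
The lemma follows because $h(1/10)+h(1/5)>1.19$.\qed

\subsection{Proof of Lemma~\ref{lem:many}}

For fixed $\lambda\ge0$, the sequence $u_j(\lambda)$ is positive as long as $2\beta_j\le\lambda$. We show that it grows very slowly after that point. A mild exponential damping then lets the last of these positive terms outweigh all the later ones.

\medskip\noindent\emph{Choice of constants.}
For $\tau\in[0,2]$, let
\[
K(\tau)=\begin{pmatrix}\tau&-1\\1&0\end{pmatrix}.
\]
Write $\tau=2\cos\phi$. The entries of $K(\tau)^q$ have the form $\pm\sin(i\phi)/\sin\phi$ with $i\in\{q-1,q,q+1\}$, understood as a limit when $\phi=0$. Thus $\|K(\tau)^q\|\le2q+2$. Fix $q$ with $2q+3\le e^{\eta q}$. By uniform continuity, there is $\delta\in(0,1)$ with the following property: if $q$ matrices are all entrywise within $\delta$ of the same $K(\tau)$, then their product has norm at most $e^{\eta q}$.

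Fix an integer $l_0\ge2/\delta$, and then an integer $s>l_0$ with $h(l_0/(2s))\le\eta$. With $d=2s\Delta$, define
\[
c=2\binom d{l_0\Delta}^{1/2},\qquad F(\lambda)=c+\sum_{l=l_0}^se^{-2\eta l\Delta}u_{l\Delta}(\lambda).
\]

\medskip\noindent\emph{Positivity.}
We claim that $F(A_1)\succeq0$ for large even $\Delta$. As $F$ is even, it suffices to consider an eigenvalue $\lambda\ge0$ of $A_1$. Abbreviate $u_j=u_j(\lambda)$. Let $l$ be the largest integer in $[l_0,s]$ with $\lambda\ge2\beta_{l\Delta}$, and let $l=l_0$ if there is none. Put $b=\max\{|u_{l\Delta}|,|u_{l\Delta-1}|\}$. We first prove that
\begin{equation}\label{eq:tail}
\sum_{l'=l+1}^se^{-2\eta l'\Delta}|u_{l'\Delta}|\le e^{-2\eta l\Delta}\,b.
\end{equation}

We may assume that $l<s$, and then $\lambda<2\beta_{(l+1)\Delta}$. By \eqref{eq:rec},
\[
\begin{pmatrix}u_{j+1}\\u_j\end{pmatrix}=K_j\begin{pmatrix}u_j\\u_{j-1}\end{pmatrix},\qquad
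K_j=\begin{pmatrix}\lambda/\beta_{j+1}&-\beta_j/\beta_{j+1}\\1&0\end{pmatrix}.
\]
The ratio $\beta_j^2/j$ decreases with $j$. So for $l\Delta\le j<d/2$,
\[
0\le\frac\lambda{\beta_{j+1}}\le\frac{2\beta_{(l+1)\Delta}}{\beta_{l\Delta}}\le2\sqrt{1+\frac1l}\le2+\frac\delta2,
\qquad
1-\frac1\Delta\le\frac{\beta_j}{\beta_{j+1}}\le1.
\]
In particular $\|K_j\|\le3$ in this range, and the entries of $K_j$ change by $O(q/\Delta)$ over $q$ consecutive values of $j$. Once $\Delta$ is large in terms of $q$ and $\delta$, any $q$ consecutive matrices $K_j$ in the range are therefore within $\delta$ of a common $K(\tau)$. Grouping the factors in runs of length $q$, we obtain
\[
|u_{l'\Delta}|\le\sqrt2\cdot3^qe^{\eta(l'-l)\Delta}\,b\qquad\text{for } l<l'\le s.
\]
The left side of \eqref{eq:tail} is thus at most $\sqrt2\cdot3^qse^{-\eta\Delta}\cdot e^{-2\eta l\Delta}b$. This proves \eqref{eq:tail} for large $\Delta$, uniformly in $\lambda$.

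If $\lambda\ge2\beta_{l\Delta}$, then \eqref{eq:mono} shows that the terms of $F(\lambda)$ with index at most $l$ are positive and that $b=u_{l\Delta}$. So $F(\lambda)\ge0$ by \eqref{eq:tail}. Otherwise $l=l_0$, and $b\le c/2$ by \eqref{eq:size}. Then \eqref{eq:tail} gives $F(\lambda)\ge c-2b\ge0$. The claim follows.

\medskip\noindent\emph{The value.}
The matrix $F(A_1)/c$ is PSD and has unit diagonal. Its other nonzero entries occur only at distances in $L$, so it is feasible for \eqref{eq:theta}. Keeping only the term $l=s$ of $F(d)$, we find
\[
\vartheta(H(d,L))\ge\frac{F(d)}c\ge\frac{e^{-\eta d}}c\binom d{d/2}^{1/2}\ge\frac{e^{-\eta d}\,2^{(1-\eta)d/2}}{2\sqrt{d+1}}.
\]
Since $\log_2e+1/2<2$, this is at least $2^{(1/2-2\eta)d}$ for large $d$.\qed

\subsection{Products and unions}

The passage from a small capacity to the failure of additivity follows \cite{Haemers,Alon}.

\begin{proof}[Proof of Corollary~\ref{cor:add}]
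The pairs $(x,x)$ form an independent set of size $n$ in $G\boxtimes\ov G$. If $G$ is vertex-transitive, then $\vartheta(G\boxtimes\ov G)=n$, so \eqref{eq:sandwich} gives $\Theta^*(G\boxtimes\ov G)=n$. For the graphs of Theorem~\ref{thm:gap}(b), with $\varepsilon/2$ in place of $\varepsilon$ and $n$ large,
\[
\Theta^*(G)\,\Theta^*(\ov G)\le(\log_2n)^C\,\frac n{\vartheta(G)}\le n^{1/2+\varepsilon}.
\]

Next let $G$ be the McLaughlin graph, and let $H=\ov G\boxtimes\ov{K_2}$ consist of two disjoint copies of $\ov G$. Then $\vartheta(H)=2\cdot275/55=10$, so $\Theta^*(G)+\Theta^*(H)<41.2$. On the other hand, $\alpha(G\boxtimes H)\ge550$, and $(G\sqcup H)^{\boxtimes2t}$ contains the disjoint union of $\binom{2t}t$ copies of $(G\boxtimes H)^{\boxtimes t}$ as an induced subgraph. Hence
\[
\Theta^*(G\sqcup H)\ge\Theta(G\sqcup H)\ge2\sqrt{550}>46.\qedhere
\]
\end{proof}

\section{The doubly nonnegative relaxation}\label{sec:schrijver}

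Tensor powers of an optimal solution of \eqref{eq:theta} may have negative entries, so they need not yield solutions of \eqref{eq:schrijver}. We move towards the optimum in small steps instead, and complete each step to a square.

\begin{proof}[Proof of Theorem~\ref{thm:schrijver}]
Write $\vartheta=\vartheta(G)$. Since $\vartheta'(G^{\boxtimes t})\le\vartheta(G^{\boxtimes t})=\vartheta^t$, only the lower bound needs proof.

Let $Y$ be optimal for \eqref{eq:theta}, and let $u$ be a real unit eigenvector for its eigenvalue $\vartheta$. After conjugating $Y$ by a diagonal matrix of signs, we may assume that $u\ge0$. We may also delete the vertices where $u$ vanishes: this preserves the eigenvalue and cannot increase $\vartheta'(G^{\boxtimes t})$. So assume that all entries of $u$ are positive. The matrix $N=Y-I$ satisfies
\[
N_{xy}=0\ \text{ whenever }x\simeq y,\qquad N\succeq\vartheta uu^{\mathsf T}-I.
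\]

Fix $\delta\in(0,1/2)$. For $s\in[\delta,1-\delta]$, the matrices
\[
L_s=(1-s)I+s\vartheta uu^{\mathsf T}
\]
form a compact family of positive definite matrices with positive entries. Given a large integer $k$, put $\varepsilon=(1-2\delta)/k$ and define
\[
P_s=L_s+\varepsilon N,\qquad(Q_s)_{xy}=\frac{(L_s)_{xy}^2}{(P_s)_{xy}}.
\]
Both $P_s$ and $Q_s$ tend to $L_s$ uniformly in $s$ as $k\to\infty$. We can therefore fix $k$, independently of $t$, such that every $P_s$ has positive entries and every $Q_s$ is PSD.

Consider
\[
Z_s=P_s^{\otimes t}+Q_s^{\otimes t}-2L_s^{\otimes t}.
\]
If $p$ and $\ell$ are the entries of $P_s^{\otimes t}$ and $L_s^{\otimes t}$ in some position, then the entry of $Z_s$ in that position is $(p-\ell)^2/p$. Hence $Z_s\ge0$. Moreover, $Z_s$ vanishes on the diagonal and on the edges of $G^{\boxtimes t}$, because $p=\ell$ there. For $s\le1-\delta-\varepsilon$ we have $P_s\succeq L_{s+\varepsilon}\succeq0$, and therefore
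\[
Z_s\succeq L_{s+\varepsilon}^{\otimes t}-2L_s^{\otimes t}.
\]
These inequalities telescope:
\[
Z':=\sum_{j=0}^{k-1}2^{-j-1}Z_{\delta+j\varepsilon}\succeq2^{-k}L_{1-\delta}^{\otimes t}-L_\delta^{\otimes t}.
\]

Let $a=1+\delta\vartheta$, so that $L_\delta\preceq aI$. The matrix $Y'=I+a^{-t}Z'$ is nonnegative, has unit diagonal, vanishes on the edges of $G^{\boxtimes t}$, and satisfies
\[
Y'\succeq2^{-k}a^{-t}L_{1-\delta}^{\otimes t}\succeq0.
\]
Put $v=u^{\otimes t}$. By Schur's product theorem, $Y'\circ vv^{\mathsf T}$ is feasible for the program \eqref{eq:schrijver} of $G^{\boxtimes t}$. Thus
\[
\vartheta'(G^{\boxtimes t})\ge v^{\mathsf T}Y'v\ge2^{-k}\Big(\frac{(1-\delta)\vartheta}{1+\delta\vartheta}\Big)^t.
\]
To finish, take $t$th roots, let $t\to\infty$, and then let $\delta\to0$.
\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{Open problems}

We do not know whether the factor $\gamma$ in Theorem~\ref{thm:rank} is necessary. Proposition~\ref{prop:flat} removes it for maximally entangled states when the entries of $B$ have modulus at most $1$.

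\begin{problem}
Does $\Theta^*(G)\le\rank B$ hold for every complex matrix $B$ that fits $G$? In particular, is $\Theta^*(G)\le7$ for the complement of the Schl\"afli graph?
\end{problem}

Theorem~\ref{thm:gap} leaves room for still larger separations, in two different senses.

\begin{problem}
Is $\vartheta(G)$ bounded by a function of $\Theta^*(G)$? Can the ratio $\vartheta(G)/\Theta^*(G)$ be as large as $n^{1-o(1)}$?
\end{problem}

Every fixed level of the Lasserre hierarchy for the independence number gives an upper bound on $\Theta(G)$ after regularization over strong powers. Our proof of Theorem~\ref{thm:schrijver} handles only the nonnegativity constraints.

\begin{problem}
Is there a fixed level of the Lasserre hierarchy whose regularization is smaller than $\vartheta(G)$ for some graph $G$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ADRSW}
A.~Ac\'in, R.~Duan, D.~E. Roberson, A.~B. Sainz and A.~Winter.
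A new property of the Lov\'asz number and duality relations between graph parameters.
\emph{Discrete Appl. Math.} 216 (2017).

\bibitem{Alon}
N.~Alon.
The Shannon capacity of a union.
\emph{Combinatorica} 18 (1998).

\bibitem{AL}
T.~Ando and M.~Lin.
Proof of a conjectured lower bound on the chromatic number of a graph.
\emph{Linear Algebra Appl.} 485 (2015).

\bibitem{Beigi}
S.~Beigi.
Entanglement-assisted zero-error capacity is upper-bounded by the Lov\'asz $\vartheta$ function.
\emph{Phys. Rev. A} 82 (2010).

\bibitem{BBLPS}
J.~Bri\"et, H.~Buhrman, D.~Leung, T.~Piovesan and F.~Speelman.
Round elimination in exact communication complexity.
In \emph{Proceedings of TQC 2015}.

\bibitem{BvM}
A.~E. Brouwer and H.~Van Maldeghem.
\emph{Strongly Regular Graphs}.
Cambridge University Press, 2022.

\bibitem{CSZ}
G.~Coutinho, T.~J. Spier and S.~Zhang.
Conic programming to understand sums of squares of eigenvalues of graphs.
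arXiv:2411.08184 (2024).

\bibitem{CLMW}
T.~S. Cubitt, D.~Leung, W.~Matthews and A.~Winter.
Improving zero-error classical communication with entanglement.
\emph{Phys. Rev. Lett.} 104 (2010).

\bibitem{CMRSSW}
T.~Cubitt, L.~Man\v{c}inska, D.~E. Roberson, S.~Severini, D.~Stahlke and A.~Winter.
Bounds on entanglement-assisted source-channel coding via the Lov\'asz $\vartheta$ number and its variants.
\emph{IEEE Trans. Inform. Theory} 60 (2014).

\bibitem{DSW}
R.~Duan, S.~Severini and A.~Winter.
Zero-error communication via quantum channels, noncommutative graphs, and a quantum Lov\'asz number.
\emph{IEEE Trans. Inform. Theory} 59 (2013).

\bibitem{GGL}
L.~Gao, S.~Gribling and Y.~Li.
On a tracial version of Haemers bound.
\emph{IEEE Trans. Inform. Theory} 68 (2022).

\bibitem{Haemers}
W.~Haemers.
On some problems of Lov\'asz concerning the Shannon capacity of a graph.
\emph{IEEE Trans. Inform. Theory} 25 (1979).

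\bibitem{LMMOR}
D.~Leung, L.~Man\v{c}inska, W.~Matthews, M.~Ozols and A.~Roy.
Entanglement can increase asymptotic rates of zero-error classical communication over classical channels.
\emph{Comm. Math. Phys.} 311 (2012).

\bibitem{LZ}
Y.~Li and J.~Zuiddam.
Quantum asymptotic spectra of graphs and non-commutative graphs, and quantum Shannon capacities.
\emph{IEEE Trans. Inform. Theory} 67 (2021).

\bibitem{Lovasz}
L.~Lov\'asz.
On the Shannon capacity of a graph.
\emph{IEEE Trans. Inform. Theory} 25 (1979).

\bibitem{Schrijver}
A.~Schrijver.
A comparison of the Delsarte and Lov\'asz bounds.
\emph{IEEE Trans. Inform. Theory} 25 (1979).

\bibitem{WD}
X.~Wang and R.~Duan.
Separation between quantum Lov\'asz number and entanglement-assisted zero-error classical capacity.
\emph{IEEE Trans. Inform. Theory} 64 (2018).

\bibitem{YKL}
H.~P. Yuen, R.~S. Kennedy and M.~Lax.
Optimum testing of multiple hypotheses in quantum detection theory.
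\emph{IEEE Trans. Inform. Theory} 21 (1975).

\end{thebibliography}

\end{document}
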